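# Uncomputability of the topological four-genus, clasp number and four-dimensional splitting number of links

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm computes the topological four-genus of a link in $S^3$, its topological clasp number, or the four-dimensional splitting number that signatures bound from below. This holds even for a fixed number of components and a fixed threshold. The splitting number in which self-crossing changes are free is also uncomputable.

## 1. Introduction

Links are ordered, oriented, and given by diagrams. Surfaces in 4-manifolds are topologically locally flat. The splitting number $\mathrm{sp}(L)$ is the least number of crossing changes between different components that turn $L$ into the split union of its components. We consider four related invariants.

* $\mathrm{sp}_4(L)$ is the least number of intersection points in a system of transverse, individually embedded annuli in $S^3\times[0,1]$ joining $L$ to the split union of its components.
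* $\mathrm{sp}_h(L)$ is the least number of crossing changes between different components needed to reach the unlink when self-crossing changes are free. It is also called the homotopy trivializing number.
* The clasp number $c_4(L)$ is the least number of double points in a system of generically immersed discs in $B^4$ bounded by $L$.
* When all linking numbers vanish, the four-genus $g_4(L)$ is the least total genus of disjoint oriented surfaces in $B^4$, one bounded by each component.

Put $\Lambda(L)=\sum_{i<j}|\mathrm{lk}(L_i,L_j)|$. Both $\mathrm{sp}_4$ and $\mathrm{sp}_h$ lie between $\Lambda$ and $\mathrm{sp}$.

### Previous results

Lower bounds for $\mathrm{sp}$ come from Khovanov homology (Batson–Seed), covering links and Alexander invariants (Cha–Friedl–Powell, Borodzik–Friedl–Powell), and Floer homology (Borodzik–Gorsky). The signature bound of Cimasoni, Conway and Zacharova [CCZ] is sharp for 127 of the 130 prime links with at most nine crossings. Conway, Nagel and Toffoli [CNT] showed that, on a dense set of parameters, multivariable signatures and nullities bound locally flat cobordisms. They therefore bound $\mathrm{sp}_4$ and $g_4$. This raises the question whether some computable bound is always sharp.

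The invariant $\mathrm{sp}_h$ has been determined for three components (Davis–Orson–Park) and four components (Bosman–Davis–Martin–Otto–Vance). Link homotopy itself is decidable (Habegger–Lin).

The strongest negative results I know are NP-hardness theorems for unlinking numbers, versions of the splitting number, and the four-ball Euler characteristic (Koenig–Tsvietkova; de Mesmay–Rieck–Sedgwick–Tancer). I know of no earlier uncomputability theorem for any of the invariants above. This account is from memory, without a literature search.

### New results

Fix disjoint recursively enumerable sets $\mathcal A,\mathcal B\subset\mathbb N$ that are *recursively inseparable*: no decidable set contains $\mathcal A$ and misses $\mathcal B$.

**Theorem A.** *The invariants $g_4$, $c_4$ and $\mathrm{sp}_4$ are not computable. More precisely, there are integers $h,k$ and computable sequences of links $L_N,L'_N$, each with a fixed number of components, with these properties.*

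1. *All linking numbers of $L_N$ vanish. We have $g_4(L_N)=h$ for $N\in\mathcal A$, and $g_4(L_N)>h$ for $N\in\mathcal B$.*
2. *$\Lambda(L'_N)=k$ for every $N$. Both $c_4(L'_N)$ and $\mathrm{sp}_4(L'_N)$ equal $k$ for $N\in\mathcal A$, and both exceed $k$ for $N\in\mathcal B$.*

**Theorem B.** *It is undecidable whether $\mathrm{sp}_h(L)=\Lambda(L)$. In particular, $\mathrm{sp}_h$ is not computable.*

I do not settle the computability of $\mathrm{sp}$ itself, of the smooth four-genus, or of the four-genus of knots.

For Theorem A, we build a link bounding surfaces whose complement has unsolvable word problem. We then perform satellite operations along curves representing the relations and a test word. If the test word is trivial, Freedman's theory gives surfaces of the same complexity for the new link. Conversely, signatures force all these curves to die in every finite 2-group quotient of the complement of any competing surface. A count of relations then shows that there is no room to kill the test word as an extra relation.

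Write $[u,v]=uvu^{-1}v^{-1}$ and ${}^uv=uvu^{-1}$. A group element *survives* if it has nontrivial image under some homomorphism to a finite 2-group. The exterior of a link $L$ is denoted $X_L$.

## 2. Two group presentations

Results like the first lemma go back to Gurevich, Slobodskoi and Kharlampovich. We give a direct proof, using Post's encoding of Turing machines and triangular matrices in the style of Abels and Kharlampovich.

**Lemma 1.** *There are a finitely presented group $\Gamma$ and a computable sequence of words $v_N$ such that $v_N=1$ for $N\in\mathcal A$, and $v_N$ survives for $N\in\mathcal B$.*

*Proof.* Take a deterministic Turing machine that halts in state $q_+$ on inputs in $\mathcal A$, and in state $q_-$ on inputs in $\mathcal B$. Let $\Sigma$ consist of its states, its tape symbols (including the blank $\square$), and end markers $\vdash,\dashv$.

Encode the instruction "in state $q$, replace $a$ by $a'$, enter state $q'$, and move" by rewriting rules, with $b$ ranging over tape symbols:
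$$
\begin{array}{lll}
\text{right:}& qab\to a'q'b, & qa{\dashv}\to a'q'\square{\dashv},\\
\text{left:}& bqa\to q'ba', & {\vdash}qa\to{\vdash}q'\square a'.
\end{array}
$$
The rules preserve the number of state letters and never decrease length. A word with exactly one state letter admits at most one rewriting, and none if the state is $q_\pm$.

Let $\mathfrak r\subset\mathbb F_2\langle\Sigma\rangle$ be the finite set consisting of $q_+$ and the differences of the two sides of each rule. Let $u_N$ be the initial configuration on input $N$. If $N\in\mathcal A$, then $u_N$ lies in the two-sided ideal $(\mathfrak r)$.

Suppose $N\in\mathcal B$, with final configuration $u'$. Let $C$ be the set of words that rewrite to $u'$. These words have length at most $|u'|$ and do not contain $q_+$. By determinism, if $v\to v'$ then $v\in C$ if and only if $v'\in C$. The indicator function of $C$ therefore extends to a linear functional that vanishes on $(\mathfrak r)$ and on all words longer than $u'$. Thus $u_N\ne0$ in the finite algebra
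$$
B_N=\mathbb F_2\langle\Sigma\rangle/(\mathfrak r,\ \text{words longer than }u').
$$
The letters generate a nilpotent ideal $I\subset B_N$.

Now let $E$ be free on generators $y_s$, for $s\in\Sigma$. Map $\mathbb F_2\langle\Sigma\rangle$ to $\mathbb F_2[E]$ by $s\mapsto y_s-1$. Define $\Gamma_0$ by adjoining generators $p,q,z$ to $E\times E$, with relations
$$
z=[p,q],\qquad z^2=[z,p]=[z,q]=1,
$$
$$
[p,(1,y_s)]=[q,(y_s,1)]=[z,(y_s,y_s)]=1.
$$
For $g\in E$, put
$$z_g={}^{(g,1)}z={}^{(1,g^{-1})}z.$$
The first expression commutes with $q$ and the second with $p$. Hence $z_g$ commutes with $z$, and conjugation shows that all the $z_g$ commute.

So $g\mapsto z_g$ extends to a homomorphism $\zeta$ from the additive group $\mathbb F_2[E]$ to $\Gamma_0$, satisfying
$${}^{(g,g')}\zeta(f)=\zeta(gfg'^{-1}).$$
Set $\Gamma=\Gamma_0/\langle\!\langle\zeta(\mathfrak r)\rangle\!\rangle$ and $v_N=\zeta(u_N)$. In $\Gamma$, the map $\zeta$ kills the ideal generated by $\mathfrak r$. Hence $v_N=1$ for $N\in\mathcal A$.

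For $N\in\mathcal B$, map $E$ to $1+I$ by $y_s\mapsto1+s$, and send
$$
(g,g')\mapsto\mathrm{diag}(g,1,g'),\quad p\mapsto1+e_{12},\quad q\mapsto1+e_{23},\quad z\mapsto1+e_{13}.
$$
The relations of $\Gamma_0$ hold, and $\zeta(f)\mapsto1+fe_{13}$. So the map descends to $\Gamma$ and does not kill $v_N$. Its image consists of upper triangular matrices over $B_N$ with diagonal in $1+I$, and these form a finite 2-group. ∎

The next lemma adapts Mihailova's fibre product.

**Lemma 2.** *There are a right-angled Artin group $A$, words $h_1,\dots,h_s$ that are linearly independent in $H_1(A;\mathbb F_2)$, and computable words $w_N$, with the following properties. Put $H=\langle h_1,\dots,h_s\rangle$.*

* *If $N\in\mathcal A$, then $w_N\in H$.*
* *If $N\in\mathcal B$, then $A$ acts through a finite 2-group on a finite set $\Omega$, with a point $\omega$ fixed by $H$ but not by $w_N$.*

*Proof.* Write $\Gamma*\langle x_0\rangle=\langle x_0,\dots,x_l\mid\rho_1,\dots,\rho_m\rangle$, and let $D$ be free on the $x_i$. Put $A=D\times D\times\mathbb Z^m$. Take the $h$'s to be the elements
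$$(x_i,x_i,0)\quad\text{and}\quad(\rho_j,1,e_j).$$
They are independent in mod 2 homology. Put $w_N=([v_N,x_0],1,0)$.

If $v_N=1$ in $\Gamma$, it is a product of conjugates of the $\rho_j^{\pm1}$. So $(v_N,1,c)\in H$ for some $c$. Its commutator with $(x_0,x_0,0)$ is $w_N$.

Suppose $v_N$ has nontrivial image in a finite 2-group $P$. Send $x_0$ to a coordinate generator of the base of $P'=(\mathbb Z/2)\wr P$. Then $[v_N,x_0]\neq1$ in $P'$. Let $A$ act on $\Omega=P'$ by $(g,g',c)\cdot\xi=g\xi g'^{-1}$, and take $\omega=1$. ∎

Let $\mathcal X$ be the standard generating set of $A$. Define two presentations.

* **$\Pi_1$** has generators $\mathcal X,t,\delta$. Its relators are the commutators defining $A$ and the $[t,h_j]$, together with $[x,\delta]$ for each generator $x$ that is the first entry of an odd number of those relators.
* **$\Pi_2$** has generators $\mathcal X,t,a,b$. Its relators are the commutators defining $A$, together with
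$$
[a,b],\qquad[a,{}^{h_j}b],\qquad[t,{}^ux]\quad(x\in\mathcal X,\ u\in\{a,b,ab\}).
$$

In both groups put $\tau_N=[t,w_N]$.

**Lemma 3.** *In each $\Pi_i$, the element $\tau_N$ is trivial for $N\in\mathcal A$ and survives for $N\in\mathcal B$.*

*Proof.* For the first claim it suffices that $t$ commute with every $h_j$. This is a relation of $\Pi_1$. In $\Pi_2$, the element $a$ commutes with $({}^{h_j}b)b^{-1}=h_j({}^bh_j)^{-1}$. Therefore
$$h_j=({}^ah_j)({}^{ab}h_j)^{-1}({}^bh_j),$$
and all three factors commute with $t$.

Let $N\in\mathcal B$, and take $\Omega,\omega$ from Lemma 2. Let $T=\{1,a,b,ab\}$ be the Klein four-group. Put $V=\mathbb F_2[\Omega]\oplus\mathbb F_2[T]$, and write $e_u$ for the basis of the second summand. Define two actions on $V$.

* $T$ acts trivially on the first summand and regularly on the second.
* $A$ permutes $\Omega$ and fixes $e_1+\omega,e_a,e_b,e_{ab}$.

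The group $Q$ generated by these actions preserves $\mathbb F_2[\Omega]$. It acts through 2-groups on this subspace and on the quotient, so it is a finite 2-group.

The subgroup $H$ fixes $\mathbb F_2[T]$ pointwise, so its action commutes with $T$. For $u\neq1$ in $T$ and $x\in A$, the element ${}^ux$ fixes $e_1$. Hence $t\mapsto e_1$ and $\delta\mapsto1$ complete homomorphisms $\Pi_i\to V\rtimes Q$. The image of $\tau_N$ is $\omega+w_N\omega\neq0$. ∎

## 3. Realizing the presentations

A *surface system* $S$ for an $n$-component link consists of compact connected oriented surfaces in $B^4$, one bounded by each component, whose only singularities are transverse interior double points. Write $g(S)$ for its total genus and $d(S)$ for its number of double points.

Such a system has a plumbed regular neighbourhood [FQ, §9.3]. Denote its exterior by $W_S$. Alexander duality gives
$$
H_1(W_S)\cong\mathbb Z^n,\qquad H_2(W_S)\cong H^1(S,\partial S)\cong\mathbb Z^{2g(S)+d(S)},\tag{1}
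$$
and the meridians form a basis of $H_1$.

We record the standard effect of crossing changes.

**Lemma 4.** *Suppose $L_-$ and $L_+$ differ by crossing changes in disjoint balls. Let $X_0$ be their common exterior outside those balls.*

*The maps $\pi_1X_0\to\pi_1X_{L_\pm}$ are onto. Their pushout is the group of the complement of the trace in $S^3\times[0,1]$. It is obtained from either link group by making the two meridians at each changed crossing commute. Elements of the two link groups with equal image in the pushout have a common preimage in $\pi_1X_0$.*

*Proof.* Each ball meets each link in a trivial two-string tangle. Its group is free of rank two and is a quotient of the group of the four-punctured boundary sphere. The two tangles together form a Hopf link. So the local pushout is $\mathbb Z^2$, which is also the group of the complement of a transverse double point. Van Kampen's theorem gives all but the last assertion.

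If $K_\pm$ are the two kernels, the pushout is $\pi_1X_0/K_-K_+$. An equation $g_+=g_-k_-k_+$ gives the common preimage $g_+k_+^{-1}=g_-k_-$. ∎

Pushing a finger of the $x$-component of an unlink along an arc representing $u$, and then through the $y$-component, therefore imposes the relation $[x,{}^uy]=1$. When $x\ne y$, a half twist in the finger, if needed, makes the linking number increase by one.

**Lemma 5.** *Let $\Pi$ be $\Pi_1$ or $\Pi_2$, with $k$ relators. There is a link $R$ with a surface system $S_0$ such that $\pi_1W_{S_0}=\Pi$, the generators of $\Pi$ are meridians, one for each component, and $\pi_1X_R\to\Pi$ is onto. Moreover:*

1. *For $\Pi_1$, we have $d(S_0)=0$ and $2g(S_0)=k$.*
2. *For $\Pi_2$, the components of $R$ are unknotted, and $S_0$ consists of individually embedded discs with $k$ intersection points. The linking number of the $x$- and $y$-components is the number of relators $[x,{}^uy]$ belonging to that pair.*

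*Proof.* Start with standard discs for an unlink in a smaller four-ball. Their complement has free fundamental group. For $\Pi_2$, perform one positive finger move per relator in the remaining collar, and apply Lemma 4.

The relators of $\Pi_1$ can be grouped in pairs $[x,u],[x,u']$. For each pair, attach two oriented bands to the $x$-component, with cores representing $u,u'$ and with feet alternating along a short arc. The boundary stays connected and the genus increases by one.

By the standard handle decomposition of a ribbon surface exterior [GS, §6.2], the bands add 2-handles along $[x,u]$ and $[x,u']$. Turned upside down, the decomposition builds the exterior from $X_R\times[0,1]$ using handles of index at least two. This gives surjectivity. ∎

## 4. Infection

Let $\boldsymbol\eta=(\eta_i)$ be curves in $X_R$ that form an unlink in $S^3$, and let $J$ be a knot. Replace each tubular neighbourhood $\nu\eta_i$ by a copy of $X_J$, compatibly with orientations. Identify the meridian of $J$ with the zero-framed longitude of $\eta_i$, and the longitude of $J$ with the meridian of $\eta_i$, up to sign.

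The ambient manifold is again $S^3$, and $R$ becomes a link $L=R(\boldsymbol\eta;J)$. This is the usual *infection*: the strands passing through each $\eta_i$ are tied into $J$.

Collapsing each $X_J$ to a solid torus gives a homology equivalence $X_L\to X_R$ that is the identity on the boundary. It preserves linking numbers and zero framings. On fundamental groups, it is the quotient by the commutator subgroups of the copies of $\pi_1X_J$.

### Constructing surfaces

We use two theorems of Freedman.

* **(F1)** A compact contractible topological 4-manifold with boundary $S^3$ is homeomorphic to $B^4$ [F82].
* **(F2)** An untwisted Whitehead double of a boundary link, with any clasp signs, bounds disjoint locally flat discs in $B^4$ whose complement has free fundamental group [F85]; see also [FT, CKP].

The following argument is due to Cochran, Friedl and Teichner [CFT], who stated it for slice discs.

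**Proposition 6.** *Let $S$ be a surface system for $R$. If every $\eta_i$ is null-homotopic in $W_S$, then $R(\boldsymbol\eta;J)$ has a surface system with the same genera and the same pattern of double points.*

*Proof.* First consider one curve $\eta$. It bounds a generically immersed disc $\Delta$ in $W_S$, say with $c$ double points. (One may work smoothly after removing a point [FQ, §8.2].) A regular neighbourhood $V$ of $\Delta$ is a self-plumbed 2-handle. Thus $V\cong\natural^c(S^1\times B^3)$. Write $\partial V=\nu\eta\cup Y$.

In the standard description of such a handle [F82, §2; GS, §6.1], $Y$ is obtained from a solid torus by zero surgery on untwisted Whitehead doubles of $c$ parallel cores. The longitude of this solid torus is the meridian $\mu$ of $\eta$. Its meridian is a longitude of $\eta$ that is null-homologous in $Y\subset B^4\setminus\Delta$, and so is the zero-framed longitude.

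Consequently $Y\cup X_J$ is zero surgery on a Whitehead double of $c$ zero-framed parallel copies of $J$. These copies form a boundary link. By (F2), $Y\cup X_J$ bounds a slice disc exterior $V'$ with free fundamental group. Also $\chi(V')=1-c=\chi(V)$. Put
$$B'=\overline{B^4\setminus V}\cup_YV'.$$
Its boundary is the infected three-sphere, and it contains the unchanged surface system $S$.

The map $\pi_1Y\to\pi_1V$ is onto, with kernel normally generated by $\mu$. Hence
$$
\pi_1\overline{B^4\setminus V}/\langle\!\langle\mu\rangle\!\rangle=1,\qquad
\pi_1\overline{W_S\setminus V}/\langle\!\langle\mu\rangle\!\rangle=\pi_1W_S.\tag{2}
$$
The image of $\pi_1X_J$ in $\pi_1V'$ is free with cyclic abelianization, so it is cyclic. Therefore $\mu$, being the longitude of $J$, dies in $V'$.

By (2), $\pi_1\overline{B^4\setminus V}$ maps trivially to $\pi_1B'$. So does $\pi_1V'$, since it is normally generated by meridians lying in $Y$. Thus $B'$ is simply connected. It has Euler characteristic one and boundary $S^3$, so it is contractible. By (F1), it is $B^4$.

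The second equation of (2) shows that the other $\eta_i$ remain null-homotopic in the new surface exterior. They still form an unlink with the same zero framings, because they bound disjoint discs in $S^3\setminus\nu\eta$. Induction completes the proof. ∎

### Forcing relations with signatures

Let $M$ be a closed oriented 3-manifold and $\phi$ a homomorphism from its fundamental group to a finite group $P$. We use three standard properties of the Cheeger–Gromov invariant $\rho(M,\phi)$ [CG, Cha, CO].

* **(R1)** If $M$ bounds a compact oriented topological 4-manifold $W$ over $P$, with induced $P$-cover $\widetilde W$, then
$$\rho(M,\phi)=\sigma(\widetilde W)/|P|-\sigma(W).$$
The invariant is additive over components of $M$.
* **(R2)** There is a constant $C_M$ such that $|\rho(M,\phi)|\le C_M$ for all $P$ and $\phi$.
* **(R3)** If $M_J$ is zero surgery on $J$ and $\phi$ has cyclic image of order $q$, then, up to a universal sign,
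$$\rho(M_J,\phi)=\frac1q\sum_{\xi^q=1}\sigma_J(\xi),$$
where $\sigma_J$ is the Levine–Tristram signature.

Combining infection with (R2) is an idea of Cochran and Teichner [CT], applied to genus bounds by Cha.

**Proposition 7.** *For every link $R$ and integer $k\ge0$ there is a knot $J$ with the following property. Let $\boldsymbol\eta$ be any unlink disjoint from $R$, and let $S$ be a surface system for $L=R(\boldsymbol\eta;J)$ with $2g(S)+d(S)\le k$. For every homomorphism $\phi$ from $\pi_1W_S$ to a finite 2-group $P$, the induced map on $\pi_1X_L$ factors through*
$$\pi_1X_R/\langle\!\langle\boldsymbol\eta\rangle\!\rangle.$$

*Proof.* Write $M=\partial W_S=X_L\cup Z$, and put $M_0=X_R\cup Z$. The plumbed manifold $Z$ and its gluing are determined by the genera of the surfaces and the signed pattern of double points. Thus only finitely many manifolds $M_0$ can occur, independently of $\boldsymbol\eta$ and $J$.

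Let $C$ be the maximum of their constants in (R2). Choose $J$ to be a connected sum of $T>C+2k$ right-handed trefoils.

The module $\mathbb F_2[P]$ has a filtration with $|P|$ trivial one-dimensional quotients. By (1),
$$b_2(\widetilde W_S)\le\dim H_2(W_S;\mathbb F_2[P])\le|P|k.$$
So (R1) gives $|\rho(M,\phi)|\le2k$.

A finite 2-group with cyclic abelianization is cyclic. Hence each copy of $\pi_1X_J$ has cyclic image, and $\phi$ induces a map $\phi_0$ on $\pi_1M_0$ and maps $\psi_i$ on the copies of $\pi_1M_J$. The image of $\psi_i$ is generated by a conjugate of $\phi_0(\eta_i)$. Let $q_i$ be its order.

We claim that
$$\rho(M,\phi)=\rho(M_0,\phi_0)+\sum_i\rho(M_J,\psi_i).\tag{3}$$
Glue copies of $M_J\times[0,1]$ to $M_0\times[0,1]$, identifying their surgery solid tori with the $\nu\eta_i$ at level one. This is a cobordism over $P$ between the manifolds on the two sides of (3).

In its $P$-cover, each component lying over a copy of $M_J$ contains exactly one lifted solid torus. The core of that torus has infinite order in the component's homology. Mayer–Vietoris now shows that all the rational second homology of the covering cobordism comes from its boundary. Its signature is therefore zero. The same holds for the cobordism itself, so (R1) proves (3).

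The trefoil has signature $-2$ when $\operatorname{Re}\xi<1/2$ and zero when $\operatorname{Re}\xi>1/2$. If $q_i>1$ is a power of two, at least half the $q_i$-th roots of unity have nonpositive real part. By (R3), every term in the sum in (3) with $q_i>1$ has absolute value at least $T$, and these terms have the same sign.

That sum has absolute value at most $C+2k<T$. Hence every $q_i$ equals one. ∎

## 5. Proof of Theorem A

Let $\Pi$ be $\Pi_1$ or $\Pi_2$, and write its presentation as $\langle x_1,\dots,x_n\mid r_1,\dots,r_k\rangle$. Fix $R,S_0$ from Lemma 5 and $J$ from Proposition 7.

### The links

Since $\Pi$ is finitely presented, the kernel of $\pi_1X_R\to\Pi$ is normally generated by finitely many curves $\eta_1,\dots,\eta_m$. Fix these, and fix loops in $X_R$ mapping to the generators of $\Pi$. All these data are finite and independent of $N$.

Given $N$, concatenate the chosen loops to get a curve $\eta_0$ mapping to $\tau_N$. Draw all the curves together with $R$. Change crossings among the $\eta_i$ until their diagram is descending. They then form an unlink, and their free homotopy classes in $X_R$ are unchanged. Set
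$$L=R(\eta_0,\dots,\eta_m;J).$$
This is $L_N$ when $\Pi=\Pi_1$, and $L'_N$ when $\Pi=\Pi_2$.

A diagram of $L$ is computable from $N$: search through Reidemeister moves until the unlink is in standard position, then tie the strands through each of its components into $J$. The linking numbers of $L$ are those of $R$.

If $N\in\mathcal A$, all the $\eta_i$ die in $\Pi$ by Lemma 3. Proposition 6 then gives $L$ a surface system of the same type as $S_0$.

### The obstruction

**Claim.** *Let $S$ be a surface system for $L$ with $2g(S)+d(S)\le k$. Then $2g(S)+d(S)=k$, and $\tau_N$ does not survive in $\Pi$.*

The proof is a pro-2 form of Stallings' argument on lower central series. Let $G$ be the pro-2 completion of $\pi_1W_S$, and let $\widehat F$ be the free pro-2 group on the $x_i$. Proposition 7 gives a homomorphism $\Pi/\langle\!\langle\tau_N\rangle\!\rangle\to G$, and hence
$$\theta:\widehat F\to G.$$
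It sends each $x_i$ to a conjugate of the corresponding meridian. By (1), $\theta$ is onto and its kernel $K$ lies in the Frattini subgroup $\Phi$ of $\widehat F$. Moreover,
$$r_1,\dots,r_k,\tau_N\in K.$$

Put $K^*=\overline{K^2[K,\widehat F]}$. Two standard facts about such minimal presentations are that $K/K^*$ is dual to $H^2(G;\mathbb F_2)$, and that elements spanning $K/K^*$ generate $K$ as a closed normal subgroup [Se, I.4.3].

Both maps
$$H^2(G;\mathbb F_2)\to H^2(\pi_1W_S;\mathbb F_2)\to H^2(W_S;\mathbb F_2)$$
are injective. For the first, a splitting of a central extension over $\pi_1W_S$ extends to its pro-2 completion. For the second, a classifying space is obtained by adding cells of dimension at least three. Therefore
$$\dim K/K^*\le2g(S)+d(S)\le k.\tag{4}$$

It suffices to show that $r_1,\dots,r_k$ are independent in $K/K^*$. In that case equality holds in (4), and $K$ is their closed normal closure. Since $\tau_N\in K$, it then dies in every finite 2-group quotient of $\Pi$.

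There is a natural map
$$K/K^*\to\Phi/\overline{\Phi^2[\Phi,\widehat F]}.\tag{5}$$
The target has a basis consisting of the $x_i^2$ and the $[x_i,x_j]$ with $i<j$. A commutator $[u,v]$ maps to $\bar u\wedge\bar v$ in the summand $\bigwedge^2\mathbb F_2^n$, where bars denote mod 2 homology classes.

**The case $\Pi_1$.** The relators map to distinct wedges $x\wedge y$ with $x,y\in\mathcal X$, the wedges $t\wedge\bar h_j$, and distinct wedges $x\wedge\delta$. These are independent by Lemma 2.

**The case $\Pi_2$.** Call two generators $x,y$ *adjacent* if a relator $[x,{}^uy]$ belongs to that pair. Since $\Lambda(L)=k$, the linking numbers force at least $k$ double points. Hence $S$ consists of individually embedded discs, and discs with nonadjacent labels are disjoint.

Let $x,z$ be distinct and nonadjacent. The exterior of their two discs has vanishing $H^2(-;\mathbb F_2)$. The argument for (4) shows that its pro-2 group is free on the images of $x,z$, and the other generators map trivially to this group. Consequently
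$$K\text{ lies in the kernel of the retraction }\widehat F\to\widehat F(x,z).\tag{6}$$

Now let $x,y$ be adjacent, and let $z$ be a third generator adjacent to neither. Map $\widehat F$ to the upper unitriangular $4\times4$ matrices over $\mathbb F_2$ by
$$x\mapsto1+e_{12},\qquad z\mapsto1+e_{23},\qquad y\mapsto1+e_{34},$$
killing all other generators. The upper left and lower right $3\times3$ blocks factor through $\widehat F(x,z)$ and $\widehat F(z,y)$. By (6), $K$ maps into the central subgroup $\{1,1+e_{14}\}$. The $(1,4)$ entry thus defines a linear functional $\lambda_{xzy}$ on $K/K^*$.

If $u$ maps to the matrix $(u_{ij})$, then ${}^uy$ maps to $1+e_{34}+u_{23}e_{24}+u_{13}e_{14}$. Hence
$$\lambda_{xzy}([x,{}^uy])=u_{23}=\text{the exponent sum of $z$ in $u$, modulo }2.$$
The functional vanishes on the relators of every other adjacent pair, since at least one member of that pair is killed.

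Suppose a subset of the relators sums to zero in $K/K^*$. By (5), it contains an even number of relators from each adjacent pair. In particular, it contains none of the relators defining $A$.

* For the pair $a,b$, apply $\lambda_{azb}$ for all $z\in\mathcal X$. Independence of the $\bar h_j$ excludes every $[a,{}^{h_j}b]$. Parity then excludes $[a,b]$.
* For a pair $t,x$, apply $\lambda_{tax}$ and $\lambda_{tbx}$. Its three relators give the vectors $(1,0),(0,1),(1,1)$. No two of these sum to zero, so none occurs.

The subset is empty, which proves the Claim.

### Conclusion

For $\Pi_1$, put $h=k/2$. The construction and the Claim give $g_4(L_N)=h$ for $N\in\mathcal A$. The Claim and Lemma 3 give $g_4(L_N)>h$ for $N\in\mathcal B$. For $\Pi_2$, they give the stated conclusions about $c_4(L'_N)$ in the same way.

It remains to treat $\mathrm{sp}_4$. Every $\eta_i$ is null-homologous in $X_R$, and each component of $R$ is unknotted. Apply Proposition 6 to one component and its standard disc, whose exterior has group $\mathbb Z$. This shows that every component of $L'_N$ is slice, for every $N$. Capping off annuli gives
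$$c_4(L'_N)\le\mathrm{sp}_4(L'_N).$$

For $N\in\mathcal A$ we have individually embedded discs with $k$ intersection points. Removing a neighbourhood of a tree joining them gives annuli from $L'_N$ to the unlink. The unlink is concordant to the split union of the components of $L'_N$. Hence $\mathrm{sp}_4(L'_N)\le k$.

An algorithm for any of the three invariants would separate $\mathcal A$ from $\mathcal B$. ∎

## 6. Proof of Theorem B

We reduce Hilbert's tenth problem to an equation in a quotient of Milnor's link group. The first step is a version of the universality of low-rank matrix completion, known from work of Shitov.

**Lemma 8.** *The following problem is undecidable. Given a finite bipartite graph, an integer $m\geq1$, and integers $c_i,c_{ij}$ attached to its vertices and edges, are there vectors $v_i\in\mathbb Z^m$ with coordinate sums $c_i$ and with $v_i\cdot v_j=c_{ij}$ on every edge?*

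*Proof.* First consider unknown rows and columns in $\mathbb Z^r$, with some coordinates and some row–column products prescribed. Number the coordinates from zero.

By the Davis–Putnam–Robinson–Matiyasevich theorem, integer solvability is undecidable for systems made of linear equations and equations $x_k=x_ix_j$ with distinct indices. Represent the unknowns by a column $v=(1,x_1,\dots,x_{r-1})$. Linear equations on a column are imposed by fully prescribed rows.

For each equation $x_k=x_ix_j$, introduce a column $v'$ with $v'_0=v'_j=1$ and $v'_i=v'_k$. Require the rows $se_0-e_i$ and $s'e_j-e_k$, with $s,s'$ unspecified, to annihilate both $v$ and $v'$. This says exactly that $s=s'=v'_i=x_i$ and $x_k=x_ix_j$. So the row–column problem is undecidable.

Now put $m=r+2$. Add rows $p_l$ and columns $q_l$, for $0\le l\le r+1$, with coordinate sums one and $p_l\cdot q_{l'}=\delta_{ll'}$. Give every old row $u$ and column $v$ coordinate sum zero, and impose
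$$u\cdot q_{r+1}=0,\qquad p_r\cdot v=0.$$
Replace prescribed coordinates by prescribed products with the $q_l$ or $p_l$.

An old solution extends by taking $p_l=q_l=e_l$, and replacing $u$ and $v$ by $(u,-\sum u_l,0)$ and $(v,0,-\sum v_l)$. Conversely, in any new solution the $p_l$ and $q_l$ are dual bases. So
$$u\cdot v=\sum_{l<r}(u\cdot q_l)(p_l\cdot v),$$
which recovers an old solution. ∎

### An equation in a nilpotent group

Fix an instance of Lemma 8. Let $F_0$ be free on generators $z_i$ indexed by the vertices, and put $F=F_0*\langle b\rangle$. Call a pair of generators *allowed* if they are equal, or if they are $z_i,z_j$ and $ij$ is not an edge. Define
$$\mathcal N=F/\langle\!\langle[x,{}^uy]:u\in F,\ (x,y)\text{ allowed}\rangle\!\rangle.\tag{7}$$

Put $Z_i=z_i-1$. Let $\mathcal R$ be the quotient of $\mathbb Z[F_0]$ by the ideal generated by all $Z_i\xi Z_j$, with $\xi\in\mathbb Z[F_0]$ and $(z_i,z_j)$ allowed. The graph has no triangles, so all products of three $Z$'s vanish. Thus $\mathcal R$ has a basis consisting of $1$, the $Z_i$, and the two monomials $Z_iZ_j,Z_jZ_i$ for each edge.

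The normal closure $M$ of $b$ in $\mathcal N$ is abelian, and it is a cyclic $\mathbb Z[F_0]$-module generated by $b$. We have $Z_jM\subset M\cap\langle\!\langle z_j\rangle\!\rangle$, and $z_i$ acts trivially on this submodule when the pair is allowed. So $M$ is a quotient of $\mathcal R$.

In fact $M\cong\mathcal R$. To see this, let $z_i$ act on $\mathcal R$ by left multiplication and $b$ by translation by $1$. Conjugates of $b$ are translations. Conjugates of $z_i$ have the form $\xi\mapsto(1+\alpha)\xi+\beta$, with $\alpha,\beta$ in the ideal $(Z_i)$. Hence the relations (7) hold, and $f\cdot b\in M$ acts by translation by $f$.

Put
$$f=m+\sum_ic_iZ_i+\sum_{ij}c_{ij}Z_iZ_j,$$
where each edge is directed from the first vertex class to the second. Choose a word $w$ in the normal closure of $b$ in $F$ that represents $f\cdot b$. We claim that
$$
w\text{ is a product of $m$ conjugates of $b$ in }\mathcal N
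\iff\text{the instance is solvable}.\tag{8}
$$

The left side says that $f$ is a sum of $m$ images of elements of $F_0$. Each such image has the form
$$1+\sum\epsilon_iZ_i+\sum\epsilon_{ij}Z_iZ_j,\qquad \epsilon_{ij}+\epsilon_{ji}=\epsilon_i\epsilon_j.$$
The coefficients $\epsilon_i$ of the $m$ summands therefore give the required vectors. Conversely, given the vectors, take the $m$ elements $\prod_i z_i^{(v_i)_l}$, listing the first vertex class before the second. Their sum is $f$. This proves (8).

### The link

The group $\mathcal N$ is generated by $n$ abelian normal subgroups, where $n$ is the rank of $F$. So it is nilpotent of class at most $n$. We can write down a finite presentation: impose this nilpotency class and, for each allowed pair $(x,y)$, make $x$ commute with $y$ and its iterated commutators with generators and their inverses, up to weight $n$. Exhaustive search then finds finitely many of the relators in (7) that present $\mathcal N$.

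Perform the corresponding finger moves on the unlink $U$, taking all moves between different components to be positive. Call the result $R$. The pushout in Lemma 4 is $\mathcal N$. Choose a knot $K\subset X_0$ representing $w$ in $\pi_1X_U$, and put $L=R\cup K$. This construction is effective. The knot $K$ has linking number $m$ with the $b$-component and zero with the others, so
$$\Lambda(L)=\Lambda(R)+m.$$

Suppose that $w$ equals, in $\mathcal N$, a product $w'$ of $m$ conjugates of $b$. By Lemma 4, we can homotope $K$ in $X_R$ to a knot in $X_0$ representing $w'$ in $X_U$. This uses only self-crossing changes. Undo the finger moves, at cost $\Lambda(R)$. The knot now has a null-homotopy that crosses the $b$-component $m$ times and misses the other components. Hence $\mathrm{sp}_h(L)=\Lambda(L)$.

Conversely, suppose $\mathrm{sp}_h(L)=\Lambda(L)$, and take a sequence of crossing changes of that cost. The linking numbers force exactly $m$ changes, all of one sign, between $K$ and the $b$-component. Every other change is either a self-crossing change of $K$ or involves an allowed pair.

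At each stage, consider the group of the link with $K$ omitted, modulo the relations making the normal closures of allowed pairs of meridians commute. By Lemma 4, a crossing change within an allowed pair identifies successive quotients. It preserves the conjugacy classes of the meridians and of $K$.

A self-crossing change of $K$ preserves its conjugacy class. Read backwards from the unlink, each change between $K$ and the $b$-component multiplies a representative of that class by a conjugate of $b$. Hence $w$ is a product of $m$ conjugates of $b$ in $\mathcal N$.

By (8) and Lemma 8, the equality $\mathrm{sp}_h(L)=\Lambda(L)$ is undecidable. ∎
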